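\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\theoremstyle{remark}
\newtheorem{rema}{{\rm\bf Remark}}

\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\m}{\mathfrak m}
\newcommand{\Id}{{\rm Id}}

\numberwithin{equation}{section}

\begin{document}
\title{BV-differential and automorphisms of modular group algebras.}
\author{Claude}
\date{Autonomous unpublished manuscript}
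\maketitle

\begin{abstract}
Let $A$ be a finite-dimensional algebra in characteristic $p$. We prove that the obstructions to integrating derivations of $A$ are central for the Gerstenhaber bracket, and that they commute with the BV-differential if $A$ is symmetric. For an arbitrary finite group we prove that the Brauer homomorphism of an elementary abelian $p$-subgroup preserves integrable derivations and obstructions. From these two facts we deduce a local-global principle for integrability and for the existence of gradings. It holds for a class of blocks that contains all blocks with abelian defect groups and is not confined to them.
\end{abstract}

\section{Introduction}

The Lie bracket on Hochschild cohomology, discovered in \cite{Ger1}, controls the deformations and the automorphisms of an algebra. For a symmetric algebra it is generated by a BV-differential \cite{Tradler}. This was extended in \cite{Volkov} and \cite{LZZ} to Frobenius algebras, under a semisimplicity assumption on the Nakayama automorphism, and the case of group algebras was studied in \cite{LiuZhou} and \cite{BKL}. The BV-differential is mostly used to compute the bracket. We apply it to a non-linear problem, the structure of the automorphism group scheme.

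In characteristic $p$ this scheme need not be reduced. The derivations tangent to its reduced part are called integrable, and only these can come from gradings or other families of automorphisms. The obstruction theory for integrability goes back to \cite{Ger3}; see also \cite{FGM}, \cite{Lin}, \cite{BR} and, for commutative rings, \cite{Miy}. It shows that the scheme is smooth if $\HH^2(A)=0$, a condition that is of little use for blocks of finite groups. For blocks one expects local control instead. Rouquier \cite{Rou} transferred gradings along stable equivalences. He pointed out that Brou\'e's conjecture would give a non-trivial grading on every block with a non-trivial abelian defect group.

In section 3 we show that the obstructions lie in the centre of the Gerstenhaber bracket and commute with the BV-differential (Theorem \ref{central}). So only this centre, and not all of $\HH^2(A)$, has to vanish for the scheme to be smooth. In section 4 we show that integrable derivations and obstructions pass from any group algebra $kG$ to $kC_G(Q)$, where $Q$ is an elementary abelian $p$-subgroup (Theorem \ref{Brauer}). This is so although an automorphism of $kG$ need not preserve $kQ$ or $kC_G(Q)$.

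In section 5 we go in the opposite direction, from a centralizer to the group (Theorem \ref{main}). We do not achieve this for all blocks, since we need a weakly closed central subgroup of the defect group and a condition on centralizers. Both hold if the defect group is abelian, and so the gradings expected in \cite{Rou} come out as a special case. No equivalence between a block and its Brauer correspondent is used, nor is the classification of finite simple groups.

\section{Basic definitions and constructions}

We fix an algebraically closed field $k$ of characteristic $p>0$ and a finite-dimensional $k$-algebra $A$. The Hochschild complex of $A$ has the terms $C^n(A)=\Hom_k(A^{\otimes n},A)$ and the differential $d$. Its cohomology $\HH^*(A)$ is a Gerstenhaber algebra, whose product we write by juxtaposition. A symmetrizing form on $A$ is a linear map $\tau:A\to k$ such that the bilinear form $\tau(ab)$ is symmetric and nondegenerate.

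\begin{theorem}\cite{Tradler}, \cite[Theorem 1]{Volkov}\label{Tradler}
Let $\tau$ be a symmetrizing form on $A$. The formula
\begin{equation}\label{Delta}
\tau\big(\Delta f(a_1,\dots,a_{n-1})\,a_n\big)=\sum_{i=1}^n(-1)^{i(n-1)}\tau\big(f(a_i,\dots,a_n,a_1,\dots,a_{i-1})\big)
\end{equation}
defines a differential $\Delta$ of degree $-1$ on $\HH^*(A)$. For homogeneous $\xi$ and $\eta$ we have
\begin{equation}\label{BV}
[\xi,\eta]=\pm\big(\Delta(\xi\eta)-\Delta(\xi)\eta-(-1)^{|\xi|}\xi\Delta(\eta)\big),
\end{equation}
where the sign depends only on the degrees.
\end{theorem}

By \eqref{BV}, a $\Delta$-stable ideal of $\HH^*(A)$ is stable under the bracket with any element. Also, an algebra homomorphism commuting with $\Delta$ preserves the bracket.

A derivation $\delta$ of $A$ is \emph{integrable} if $A[[s]]$ has a $k[[s]]$-algebra automorphism congruent to $\Id+s\delta$ modulo $s^2$. Inner derivations are integrable. We denote by $\Int(A)\subset\HH^1(A)$ the set of classes of integrable derivations.

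The derivations of $A$ form the tangent space of the group scheme $\Aut(A)$ at the identity. As for any algebraic group scheme over a perfect field \cite[III, \S3, no.~6]{DG}, the completed local ring at this point has the form
\begin{equation}\label{local}
k[[t_1,\dots,t_l,y_1,\dots,y_m]]/I,\qquad I=(y_1^{q_1},\dots,y_m^{q_m}),
\end{equation}
where the $q_j>1$ are powers of $p$. Let $c_j(\delta)$ be the $y_j$-coordinate of $\delta$. An automorphism of $A[s]/(s^n)$ extending $\Id+s\delta$ is given by series $t_i(s)$ and $y_j(s)=c_j(\delta)s+\cdots$ with $y_j(s)^{q_j}\equiv0\pmod{s^n}$. It exists if and only if $c_j(\delta)=0$ whenever $q_j<n$. Hence $\delta$ is integrable if and only if such an automorphism exists for every $n$. Moreover, $\Int(A)$ is a subspace of codimension $m$ in $\HH^1(A)$, and the integrable derivations form the Lie algebra of $\Aut(A)_{\rm red}$.

Let $f$ be a Hochschild $2$-cocycle and $n\ge1$. We call the class of $f$ an \emph{obstruction of order} $n$ if there is a linear map $\alpha:A\to A[s]/(s^{n+1})$ such that
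\begin{equation}\label{obs}
\alpha(a)\equiv a\pmod s,\qquad \alpha(a)\alpha(b)=\alpha(ab)+s^nf(a,b)\qquad(a,b\in A).
\end{equation}
This depends only on the class, because adding $s^n\gamma$ to $\alpha$ adds $d\gamma$ to $f$. Let $A_f$ be the module $A[s]/(s^{n+1})$ with the product $a*b=ab+s^nf(a,b)$. Then \eqref{obs} says that $\alpha$ extends to an isomorphism of $k[s]/(s^{n+1})$-algebras $A_f\to A[s]/(s^{n+1})$ which is the identity modulo $s$. We denote by $\Ob(A)\subset\HH^2(A)$ the linear span of the obstructions of all orders.

Central idempotents lift uniquely modulo nilpotent ideals, and systems of matrix units lift uniquely up to conjugation. So $\Int$ and $\Ob$ are compatible with direct products of algebras and with the isomorphism between the Hochschild cohomology of $A$ and that of a matrix algebra over $A$.

We say that a grading $A=\bigoplus_{i\in\mathbb Z}A_i$ has \emph{socle degree} $a$ if some symmetrizing form vanishes on all $A_i$ with $i\ne a$. Inner automorphisms preserve symmetrizing forms. So a grading of non-zero socle degree gives a non-trivial torus in the outer automorphism group $\Out(A)$.

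\begin{prop}\label{grading}
Let $A$ be an indecomposable symmetric algebra. Then $A$ has a $\mathbb Z$-grading of socle degree prime to $p$ if and only if $\Delta\delta$ is invertible for some $\delta\in\Int(A)$.
\end{prop}

\begin{proof}
Let $\omega:Z(A)\to k$ be the unique algebra homomorphism. For an automorphism $\alpha$ define $z_\alpha\in Z(A)$ by $\tau(\alpha(b))=\tau(z_\alpha b)$. Since $z_{\alpha\alpha'}=z_{\alpha'}\alpha'^{-1}(z_\alpha)$, the map $\chi(\alpha)=\omega(z_\alpha)$ is a character of $\Aut(A)_{\rm red}$. By \eqref{Delta} its differential is $\delta\mapsto\omega(\Delta\delta)$.

Gradings correspond to cocharacters $\lambda$ of $\Aut(A)_{\rm red}$. Given a grading, write the component of $\tau$ supported on $A_i$ as $b\mapsto\tau(z_ib)$ with $z_i\in Z(A)$. Then $\chi(\lambda(t))=\sum_i\omega(z_i)t^i$. So $\chi(\lambda(t))=t^a$ if and only if $z_a$ is invertible. The character $\chi$ does not depend on the choice of $\tau$, and hence this holds if and only if the socle degree is $a$.

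The Lie algebra of a smooth affine group is spanned by the Lie algebras of a maximal torus and of smooth unipotent subgroups. Therefore the differential of $\chi$ is non-zero if and only if $p\nmid a$ for some $\lambda$.
\end{proof}

\section{Obstructions and the BV-differential}

The first part of the next theorem is a form of the obstruction theory of \cite{Ger3}. We need it together with the action of a group, so we include the proof.

\begin{theorem}\label{central}
{\rm 1)} Let $W\to\Out(A)$ be a homomorphism from a finite group of order prime to $p$. Then
$$\dim\Ob(A)^W=\dim\big(\HH^1(A)/\Int(A)\big)^W.$$

{\rm 2)} $[o,\eta]=0$ for all $o\in\Ob(A)$ and $\eta\in\HH^*(A)$.

{\rm 3)} If $A$ is symmetric, then $\Delta(o\eta)=o\Delta(\eta)$ for all $o\in\Ob(A)$ and $\eta\in\HH^*(A)$.
\end{theorem}

\begin{proof}
1) Let $\m$ be the maximal ideal of $k[[t,y]]$ in \eqref{local}. Lift the tautological automorphism to a linear map $\tilde\alpha:A\to A\otimes k[[t,y]]$. The $y_j^{q_j}$ form a basis of $I/\m I$, so
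$$\tilde\alpha(a)\tilde\alpha(b)-\tilde\alpha(ab)\equiv\sum_jy_j^{q_j}f_j(a,b)\pmod{\m I}$$
for some cochains $f_j$. By associativity they are cocycles. Let $o_j$ be their classes. Putting $y_j=s$ and all other variables equal to $0$, we see that $o_j$ is an obstruction of order $q_j$.

Let $\alpha$ satisfy \eqref{obs}. Modulo $s^n$ it is an automorphism, so it agrees modulo $s^n$ with the value of $\tilde\alpha$ at some series $t_i(s)$, $y_j(s)$ without constant terms. Hence
\begin{equation}\label{class}
[f]=\sum_j\lambda_jo_j,\qquad\text{where }\ y_j(s)^{q_j}\equiv\lambda_js^n\pmod{s^{n+1}}.
\end{equation}
Thus the $o_j$ span $\Ob(A)$.

Suppose that $\sum\lambda_jo_j=0$ and not all $\lambda_j$ vanish. Let $I'\supset\m I$ be the kernel of the functional on $I$ that sends $y_j^{q_j}$ to $\lambda_j$. Then $\tilde\alpha$ can be corrected to an automorphism over $k[[t,y]]/I'$. So the map $k[[t,y]]/I'\to k[[t,y]]/I$ has a section, which sends $y_j$ to $y_j+\varepsilon_j$ with $\varepsilon_j\in I/I'$. This gives $y_j^{q_j}=(y_j+\varepsilon_j)^{q_j}=0$ modulo $I'$ for all $j$, a contradiction. Hence the $o_j$ form a basis of $\Ob(A)$.

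For a power $q$ of $p$ let $\Ob_q$ be the span of the obstructions of order at most $q$. By \eqref{class} it is spanned by the $o_j$ with $q_j\le q$. For $q>1$ let $F_q\subset\HH^1(A)$ consist of the classes of those $\delta$ for which $\Id+s\delta$ extends to an automorphism modulo $s^q$. A linear lift of such an automorphism satisfies \eqref{obs} with $n=q$, and by \eqref{class}
$$[f]\equiv\sum_{q_j=q}c_j(\delta)^qo_j\pmod{\Ob_{q/p}}.$$
So $\delta\mapsto[f]$ is a semilinear bijection $F_q/F_{pq}\to\Ob_q/\Ob_{q/p}$. It is defined without coordinates and therefore commutes with automorphisms of $A$. We have $F_p=\HH^1(A)$, $\Ob_1=0$ and $F_q=\Int(A)$ for large $q$. Since taking $W$-invariants is exact, 1) follows.

2) Let $f$ and $\alpha$ satisfy \eqref{obs}. The Hochschild complex of $A_f$ over $k[s]/(s^{n+1})$ is $C^*(A)[s]/(s^{n+1})$ with the differential $d\pm s^n[f,-]$. Reduction modulo $s^n$ is surjective on its cohomology, because this is so for the isomorphic algebra $A[s]/(s^{n+1})$. Thus every cocycle $g\in C^*(A)$ lifts to a cocycle $g+s^ng'$ of this complex. This means that $[f,g]=\mp dg'$.

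3) We have $\tau(\alpha(a)\alpha(b))=\tau(\alpha(b)\alpha(a))$. Choose $c\in A$ such that the coefficient of $s^n$ in $\tau(\alpha(a))$ is $\tau(ca)$. Comparing the coefficients of $s^n$ and using \eqref{Delta}, we get
$$\tau(\Delta f(a)\,b)=\tau\big(f(b,a)-f(a,b)\big)=\tau\big(c(ab-ba)\big)=\tau\big((ca-ac)b\big).$$
So $\Delta f$ is an inner derivation, and $\Delta$ vanishes on $\Ob(A)$. Now apply 2) and \eqref{BV}.
\end{proof}

\begin{coro}
If no non-zero element of $\HH^2(A)$ is central in the graded Lie algebra $\HH^*(A)$, then $\Aut(A)$ is smooth and every derivation of $A$ is integrable.
\end{coro}

\section{The Brauer homomorphism}

Let $A=A_0\oplus P$, where $A_0$ is a subalgebra and $P$ is an $A_0$-subbimodule, and let $\pr:A\to A_0$ be the projection. Restricting a cochain to $A_0$ and composing with $\pr$ gives a chain map. We denote by $\beta:\HH^*(A)\to\HH^*(A_0)$ the induced map. The proof of the next lemma uses an analogue of the Duflo--Serganova functor \cite{DS}.

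\begin{lemma}\label{DS}
Let $x\in Z(A_0)$ satisfy $x^p=0$, and put $\partial a=xa-ax$. If $P$ is a free $k[\partial]/(\partial^p)$-module, then $\beta(\Ob(A))\subset\Ob(A_0)$ and $\beta(\Int(A))\subset\Int(A_0)$.
\end{lemma}

\begin{proof}
We have $\partial^{p-1}a=\sum_{i=0}^{p-1}x^iax^{p-1-i}$ and $\Ker\partial=A_0\oplus\partial^{p-1}A$. As $\partial$ is a derivation, the second summand is an ideal of $\Ker\partial$. So $\pr$ is multiplicative on $\Ker\partial$.

Let $\alpha:A_f\to A[s]/(s^{n+1})$ be as in \eqref{obs}, and put $\tilde x=\alpha^{-1}(x)$. Note that $A_f/s^nA_f=A[s]/(s^n)$. Suppose that $1\le j<n$ and
$$\tilde x\equiv x+z+s^jy\pmod{s^{j+1}},\qquad z\in sA_0[s],\ y\in P.$$
Then $0=\tilde x^p\equiv(x+z)^p+s^j\partial^{p-1}y$. Hence $\partial^{p-1}y=0$, and $y=\partial w$ for some $w$. Conjugation by $1+s^jw$ removes the term $s^jy$. So, after composing $\alpha$ with an inner automorphism congruent to $\Id$ modulo $s$, we may assume that $\tilde x\equiv x+z\pmod{s^n}$ with $z\in sA_0[s]$.

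Let $Y$ be the centralizer of $\tilde x$ in $A_f$, and let $Y'$ be the centralizer of $x+z$ in $A[s]/(s^n)$. The map $\alpha$ identifies them with $(\Ker\partial)[s]/(s^{n+1})$ and $(\Ker\partial)[s]/(s^n)$. Thus $Y$ maps onto $Y'$, and
$$\dim Y'=n\dim A_0+n\dim(P\cap\Ker\partial).$$
On the other hand, $Y'$ is the sum of its intersections with $A_0[s]/(s^n)$ and $P[s]/(s^n)$. The $s$-adic filtration shows that the second one has dimension at most $n\dim(P\cap\Ker\partial)$. It follows that $A_0\subset Y'$.

So there is a linear map $\gamma:A_0\to A$ such that $\tilde a=a+s^n\gamma(a)$ lies in $Y$ for all $a\in A_0$. For $a,b\in A_0$ we have
$$\tilde a*\tilde b=\widetilde{ab}+s^n(f+d\gamma)(a,b).$$
The map $\pr\circ\,\alpha$ is multiplicative on $Y$. Hence $\alpha_0(a)=\pr(\alpha(\tilde a))$ satisfies \eqref{obs} for the algebra $A_0$ and the cocycle $\pr\circ f|_{A_0\otimes A_0}+d(\pr\circ\,\gamma)$. This proves the first inclusion.

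Now let $f=0$, $n\ge2$ and $\alpha\equiv\Id+s\delta\pmod{s^2}$. Then $\alpha_0$ is an automorphism modulo $s^n$, and its coefficient of $s$ represents $\beta(\delta)$. If $\delta$ is integrable, then $n$ can be arbitrary, and so $\beta(\delta)$ is integrable.
\end{proof}

Let $G$ be a finite group. We use the standard symmetrizing form of $kG$ and its restrictions to blocks. The algebra $\HH^*(kG)$ is identified with $H^*(G,kG)$, where $G$ acts by conjugation \cite{SW}. For a subgroup $S\le G$, Shapiro's lemma gives
\begin{equation}\label{Shapiro}
H^*(S,kG)=\bigoplus_g\tr_{C_S(g)}^S\big(H^*(C_S(g),k)\,g\big),
\end{equation}
where $g$ runs over representatives of the $S$-orbits in $G$. The $g$-component of a class is the coefficient of $g$ in its restriction to $C_S(g)$.

For an elementary abelian $p$-subgroup $Q$ of $G$ take $A_0=kC_G(Q)$, and let $P$ be spanned by $G\setminus C_G(Q)$. We obtain a map
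$$\beta_Q:\HH^*(kG)\to\HH^*(kC_G(Q)).$$
In terms of group cohomology, $\beta_Q=\pr\circ\res_{C_G(Q)}$. In degree zero it is the usual Brauer homomorphism $\Br_Q$. If $Q\le Q'$, then $\beta_{Q'}$ factors through $\beta_Q$.

\begin{theorem}\label{Brauer}
Let $G$ be a finite group and $Q$ an elementary abelian $p$-subgroup of $G$.

{\rm 1)} $\beta_Q$ is a homomorphism of BV-algebras.

{\rm 2)} $\beta_Q$ maps $\Int(kG)$ into $\Int(kC_G(Q))$ and $\Ob(kG)$ into $\Ob(kC_G(Q))$.

{\rm 3)} The maps $\beta_Q$ with $|Q|=p$ embed $\Ob(kG)$ in $\bigoplus_Q\Ob(kC_G(Q))$.
\end{theorem}

\begin{proof}
1) It is clear from \eqref{Delta} that $\beta_Q$ commutes with $\Delta$. Put $C=C_G(Q)$. We claim that
\begin{equation}\label{trzero}
\tr_L^C\big(H^*(L,kC)\big)=0\qquad\text{if }L\le C,\ Q\not\le L.
\end{equation}
Indeed, take $u\in Q\setminus L$. As $u$ acts trivially on $kC$, restriction from $L\times\langle u\rangle$ to $L$ is surjective. So the transfer from $L$ to $L\times\langle u\rangle$ is zero.

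The sum of the subspaces $\tr_L^CH^*(L,kG)$ over all such $L$ is an ideal of $H^*(C,kG)$. It contains $H^*(C,P)$ by \eqref{Shapiro}, and it is killed by $\pr$ by \eqref{trzero}. So $H^*(C,P)$ is an ideal, and $\beta_Q$ is multiplicative.

2) We use a generic shifted cyclic subgroup, as in the theory of rank varieties \cite{Carlson}. Let $u_1,\dots,u_r$ be a basis of $Q$. Choose $\zeta_1,\dots,\zeta_r\in k$ linearly independent over $\mathbb F_p$, and put $x=\sum\zeta_j(u_j-1)$. Then $x\in Z(kC)$ and $x^p=0$.

The group $Q\times Q$ acts on $G$ by $(u,v)g=ugv^{-1}$. The module $P$ is a direct sum of modules $k[(Q\times Q)/L]$, where $L$ does not contain the diagonal. Such a summand is a truncated polynomial algebra. The operator $\partial$ acts on it as multiplication by an element that is congruent to $\sum\zeta_j((u_j,u_j)-1)$ modulo the square of the radical. By the choice of the $\zeta_j$, this element does not lie in the square of the radical. So it can be taken as one of the variables, and the summand is free over $k[\partial]/(\partial^p)$. Thus Lemma \ref{DS} applies.

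3) Let $o\in\HH^2(kG)$ have a non-zero component in $H^2(C_G(g),k)$. Take $Q$ of order $p$ in the centre of a Sylow $p$-subgroup of $C_G(g)$. Restriction from $C_G(g)$ to $C_G(g)\cap C_G(Q)$ is injective, so $\beta_Q(o)\ne0$.
\end{proof}

The next corollary follows from Theorem \ref{Brauer} and Proposition \ref{grading}.

\begin{coro}\label{descent}
Let $kGb$ be any block, $Q$ an elementary abelian $p$-subgroup of $G$, and $e$ a block idempotent of $kC_G(Q)$ with $\Br_Q(b)e=e$. If $kGb$ has a $\mathbb Z$-grading of socle degree prime to $p$, then so does $kC_G(Q)e$.
\end{coro}

\section{The local-global principle}

In this section $B=kGb$ is a block with a maximal Brauer pair $(D,e_D)$. For $Q\le D$ let $(Q,e_Q)$ be the Brauer pair contained in $(D,e_D)$. We use the following standard facts (see \cite{AB} or \cite[Chapters 6 and 8]{LinBook}). Every $b$-Brauer pair is conjugate to a pair $(Q,e_Q)$ such that $C_D(Q)$ is a defect group of $e_Q$. If $Q\le Z(D)$, then $D$ is a defect group of $e_Q$, and $N_G(Q,e_Q)=C_G(Q)\big(N_G(D,e_D)\cap N_G(Q)\big)$. In particular $N_G(Q,e_Q)/C_G(Q)$ is then a $p'$-group. For an abelian $p$-group $S$ we write $\Omega(S)$ for its largest elementary abelian subgroup and $\Phi(S)$ for its Frattini subgroup.

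Let $Z\le Z(D)$ be an elementary abelian subgroup which is \emph{weakly closed}, that is, no other $G$-conjugate of $Z$ lies in $D$. Put
$$C=C_G(Z),\qquad e=e_Z,\qquad W=N_G(Z,e)/C,$$
and define $\pi:\HH^*(B)\to\HH^*(kCe)$ by $\pi(\xi)=\beta_Z(\xi)e$. It is a homomorphism of BV-algebras.

\begin{lemma}\label{onto}
The image of $\pi$ is $\HH^*(kCe)^W$. If $Q\le Z(G)$, and $\eta\in\HH^1(kCe)^W$ satisfies $\res_Q\eta=0$, then $\eta=\pi(\delta)$ for some $\delta$ with $\res_Q\delta=0$.
\end{lemma}

\begin{proof}
Clearly the image consists of invariants. Regard $\eta\in\HH^*(kCe)$ as a class in $H^*(C,kG)$. By the Mackey formula,
$$\beta_Z(\tr_C^G\eta)=\sum_{g\in C\backslash G/C}\tr_{C\cap{}^gC}^C\big(\pr\res_{C\cap{}^gC}{}^g\eta\big).$$
The terms with $Z\not\le{}^gC$ vanish by \eqref{trzero}. In the other terms $Z'=Z\cdot{}^gZ$ is elementary abelian, $C\cap{}^gC=C_G(Z')$, and the class in parentheses equals $\beta_{Z'}({}^g\eta)=\beta_{Z'}({}^g\eta)\Br_{Z'}({}^ge)$. If ${}^gZ\ne Z$, then $Z'$ is not conjugate to a subgroup of $D$, and so $\Br_{Z'}({}^ge)=0$. Only the terms with $g\in N_G(Z)$ remain. Therefore
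$$\pi\big(b\tr_C^G\eta\big)=\sum_{w\in W}{}^w\eta.$$
This proves the first assertion, since $p\nmid|W|$. The second follows from the equality $\res_Q\tr_C^G\eta=\sum_{g\in G/C}{}^g(\res_Q\eta)$.
\end{proof}

Let us describe $\pi$ when $D$ is abelian and $Z=\Omega(D)$. This subgroup is weakly closed. The inertial quotient $E=N_G(D,e_D)/C_G(D)$ is a $p'$-group, so it acts faithfully on $Z$, and $W=E$. The block $e$ has trivial inertial quotient. Hence $kCe$ is a matrix algebra over $kD$ \cite{BP}.

Consider the $E$-equivariant maps
$$Z(kCe)\to Z(kC_G(D)e_D)\leftarrow kD,\qquad z\mapsto\Br_D(z)e_D,\qquad u\mapsto ue_D.$$
The second one is bijective, because $D$ is a central defect group of $e_D$. The first one is surjective, because $\Br_D(\tr_D^Ca)e_D=\tr_D^{C_G(D)}a$ for $a\in kC_G(D)e_D$. By dimension it is bijective too. So we identify $Z(kCe)$ with $kD$. An automorphism of a matrix algebra over $kD$ that fixes the centre is inner. Thus $\pi$ becomes a surjection
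$$\pi:\HH^*(B)\to\HH^*(kD)^E.$$
For $Q\le Z$, the condition $\res_Q\eta=0$ on a class $\eta\in\HH^1(kD)$ means that the derivation $\eta$ vanishes on $Q$.

By \cite[\S5.2]{Gor}, $D=C_D(E)\times[D,E]$, and both factors are direct products of $E$-stable homocyclic groups. In the radical of the group algebra of each of these groups choose an $E$-stable complement to the square of the radical, and split it into simple $kE$-modules. Bases of these simple modules give a presentation
\begin{equation}\label{kD}
kD=k[x_1,\dots,x_n]/(x_1^{p^{a_1}},\dots,x_n^{p^{a_n}}).
\end{equation}
A derivation $\eta$ of $kD$ is integrable if and only if $\eta(x_i)^{p^{a_i}}=0$ for all $i$. Indeed, in this case $x_i\mapsto x_i+s\eta(x_i)$ integrates it, and the converse follows by raising the image of $x_i$ to the power $p^{a_i}$.

Let $V$ be one of the chosen simple modules. Let $\theta_V$ be the derivation which is the identity on $V$ and zero on the other ones. It is $E$-invariant and integrable. It acts on the socle element $\prod x_i^{p^{a_i}-1}$ by the scalar $-\dim V$, which is non-zero in $k$ because $\dim V$ divides $|E|$. By \eqref{Delta}, the element $\Delta\theta_V$ is invertible.

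The following lemma is the place where the BV-differential is essential.

\begin{lemma}\label{key}
Let $D$ be abelian, and let $Q\le Z(G)$ be an elementary abelian $p$-subgroup. Let $o\in\HH^2(B)$ be a non-zero class such that

{\rm a)} $\Delta(o\eta)=o\Delta(\eta)$ for all $\eta\in\HH^*(B)$;

{\rm b)} $\beta_{Q'}(o)=0$ for all elementary abelian $p$-subgroups $Q'>Q$.

\noindent Then $Q=\Omega(D)$.
\end{lemma}

\begin{proof}
Being central, $Q$ lies in $D_1=C_D(E)$. Let $J$ be the annihilator of $o$ in $\HH^*(B)$. By a) it is a $\Delta$-stable ideal. Put $r=\rk(Q\cap\Phi(D))$. We first show that
\begin{equation}\label{product}
\delta_0\delta_1\cdots\delta_r\in J\qquad\text{if }\ \delta_j\in\HH^1(B),\ \res_Q\delta_j=0\quad(0\le j\le r).
\end{equation}

Since $b=\tr_D^Ga$ for some $a\in B^D$, every class $\xi\in\HH^*(B)$ equals $\tr_D^G(\res_D\xi\cdot a)$. So $\res_D$ is injective on $\HH^*(B)$. Decompose $\res_Do$ as in \eqref{Shapiro}. For $g\in G$ and $S=C_D(g)$, the $g$-component can be read off from $\beta_{\Omega(S)}(o)$. By b), $\res_Do$ is therefore a sum of transfers from subgroups $S\le D$ with $\Omega(S)=Q$. It is enough to prove that $\res_S(\delta_0\cdots\delta_r)=0$ for every such $S$.

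Decompose each $\res_S\delta_j$ as in \eqref{Shapiro}. Its components are homomorphisms to $k$ which are defined on subgroups containing $Q$ and vanish on $Q$. By the Mackey formula, the product is a sum of transfers of classes of the form $\chi_0\cdots\chi_r\,g$, where $Q\le S'\le S$ and $\chi_j\in\Hom(S'/Q,k)\subset H^1(S',k)$. The $p$-th power map identifies $S'/Q$ with $\Phi(S')$, and the rank of this group is $\rk(Q\cap\Phi(S'))\le r$. So the $\chi_j$ are linearly dependent. Moreover, every element of $\Hom(S'/Q,k)$ has square zero in $H^*(S',k)$. For odd $p$ this is clear. For $p=2$ it holds because a homomorphism $S'\to\mathbb Z/2$ that vanishes on $\Omega(S')$ lifts to $\mathbb Z/4$. Hence $\chi_0\cdots\chi_r=0$, and \eqref{product} is proved.

Now take $Z=\Omega(D)$. The ideal $\pi(J)$ of $\HH^*(kD)^E$ is stable under $\Delta$ and under brackets. It contains no invertible element of degree zero, because $Z(B)$ is local and $o\ne0$. By \eqref{product} and Lemma \ref{onto}, it contains the product of any $r+1$ $E$-invariant derivations of $kD$ that vanish on $Q$.

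We have
$$r':=\rk(D_1/Q)=r+\rk D_1-\rk Q\ge r.$$
Choose $u_1,\dots,u_{r'}\in D_1$ and homomorphisms $\psi_1,\dots,\psi_{r'}:D\to k$ vanishing on $Q[D,E]$, such that $\psi_i(u_i)=1$ and $\psi_i(u_j)=0$ for $i\ne j$. The derivations $\partial_i(u)=\psi_i(u)u$ ($u\in D$) are $E$-invariant and vanish on $Q$. The bracket with $u_j$ is a derivation of degree $-1$ of the cup product, and it sends $\eta\in\HH^1(kD)$ to $\pm\eta(u_j)$.

If $r'>r$, then $\partial_1\cdots\partial_{r+1}\in\pi(J)$. Taking brackets with $u_1,\dots,u_{r+1}$, we get $u_1\cdots u_{r+1}\in\pi(J)$, which is impossible. So $Q=\Omega(D_1)$.

If $[D,E]\ne1$, take one of the chosen simple modules $V$ in the group algebra of $[D,E]$. Then $\theta_V$ vanishes on $D_1$, and $\theta_V\partial_1\cdots\partial_r\in\pi(J)$. Taking brackets with $u_1,\dots,u_r$, we get $u_1\cdots u_r\theta_V\in\pi(J)$. Hence $\pi(J)$ contains $\theta_V$ and the invertible element $\Delta\theta_V$, which is impossible too. So $D=D_1$ and $Q=\Omega(D)$.
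\end{proof}

We return to an arbitrary defect group and prove a converse to Theorem \ref{Brauer} and Corollary \ref{descent}.

\begin{theorem}\label{main}
Let $B$ be a block of $kG$ with defect group $D$, and let $Z\le Z(D)$ be a weakly closed elementary abelian subgroup. Suppose that $C_D(Q)$ is abelian for every non-trivial elementary abelian subgroup $Q\le D$ that does not contain $Z$. Then:

{\rm 1)} a class $\delta\in\HH^1(B)$ is integrable if and only if $\pi(\delta)$ is integrable;

{\rm 2)} $\pi$ induces an isomorphism $\Ob(B)\simeq\Ob(kCe)^W$;

{\rm 3)} $B$ has a $\mathbb Z$-grading of socle degree prime to $p$ if and only if $kCe$ has one.
\end{theorem}

\begin{proof}
Let us show that $\pi$ is injective on $\Ob(B)$. Let $o\in\Ob(B)$ be non-zero. Choose an elementary abelian $p$-subgroup $Q$ of maximal order with $\beta_Q(o)\ne0$. By Theorem \ref{Brauer}, $Q\ne1$ and $\beta_Q(o)=\beta_Q(o)\Br_Q(b)$. After conjugation we may assume that $Q\le D$, that $o'=\beta_Q(o)e_Q$ is non-zero, and that $C_D(Q)$ is a defect group of $e_Q$.

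Suppose that $Z\not\le Q$. Then $C_D(Q)$ is abelian. Consider the block $kC_G(Q)e_Q$ and the class $o'$. Condition a) of Lemma \ref{key} holds by Theorems \ref{Brauer} and \ref{central}, and condition b) holds by the maximality of $Q$. So $Q=\Omega(C_D(Q))\ge Z$, a contradiction. Thus $Z\le Q$ and $o'=\beta_Q(\pi(o))e_Q$. In particular $\pi(o)\ne0$.

By Theorem \ref{Brauer} and Lemma \ref{onto}, $\pi$ induces an injection and a surjection
$$\Ob(B)\hookrightarrow\Ob(kCe)^W,\qquad \HH^1(B)/\Int(B)\twoheadrightarrow\big(\HH^1(kCe)/\Int(kCe)\big)^W.$$
By part 1) of Theorem \ref{central}, the two sources have the same dimension, and so do the two targets. Hence both maps are bijective. This proves 1) and 2).

One implication of 3) is Corollary \ref{descent}. For the other one, let $\eta\in\Int(kCe)$ be such that $\Delta\eta$ is invertible. The group $W$ preserves $\Int(kCe)$, commutes with $\Delta$ and acts trivially on the residue field of $Z(kCe)$. So we may replace $\eta$ by its average over $W$. By Lemma \ref{onto}, $\eta=\pi(\delta)$ for some $\delta$, and $\delta$ is integrable by 1). The element $\Delta\delta$ of the local ring $Z(B)$ has an invertible image, so it is invertible. It remains to apply Proposition \ref{grading}.
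\end{proof}

The condition on centralizers holds, for example, if $D$ has a cyclic centre and an abelian subgroup of index $p$, and $Z=\Omega(Z(D))$. Indeed, in such a group every non-central element has an abelian centralizer. If $D$ is abelian, then all the assumptions hold for $Z=\Omega(D)$, and the answer is explicit.

\begin{coro}
Let $B$ be a block with an abelian defect group $D\ne1$ and inertial quotient $E$.

{\rm 1)} In the notation of \eqref{kD}, a class $\delta\in\HH^1(B)$ is integrable if and only if $\pi(\delta)(x_i)^{p^{a_i}}=0$ for all $i$.

{\rm 2)} If $D$ is homocyclic, then $\Int(B)$ has codimension $\rk C_D(E)$ in $\HH^1(B)$. In particular, $\Aut(B)$ is then smooth if and only if $C_D(E)=1$.

{\rm 3)} $B$ has a $\mathbb Z$-grading of socle degree prime to $p$.
\end{coro}

\begin{proof}
Apply Theorem \ref{main} and the description of $\Int(kD)$ given after \eqref{kD}. For homocyclic $D$ this description identifies $\HH^1(kD)/\Int(kD)$ with $\Hom(D,k)$, whose $E$-invariants have dimension $\rk C_D(E)$. For 3), use any of the derivations $\theta_V$ and Proposition \ref{grading}.
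\end{proof}

\begin{rema}
We do not know whether, for an arbitrary finite group, a class $\delta\in\HH^1(kG)$ is integrable as soon as all $\beta_Q(\delta)$ with $Q\ne1$ are. The gradings constructed above are not claimed to be non-negative.
\end{rema}

\end{document}
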